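\documentclass[11pt, reqno]{amsart}
\usepackage{amssymb, amsmath, hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\alg}{\overline{\mathbb{Q}}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Aff}{\mathbb{A}}
\newcommand{\Oc}{\mathcal{O}}
\newcommand{\Ac}{\mathcal{A}}
\newcommand{\Hc}{\mathcal{H}}
\newcommand{\Pc}{\mathcal{P}}
\newcommand{\gr}{\mathrm{gr}}
\newcommand{\Gam}{\mathbf{\Gamma}}
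\newcommand{\re}{\operatorname{Re}}

\title[Determinants of exponential periods]{Determinants of exponential periods \\ and irregular Hodge numbers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The Gross--Deligne conjecture has a counterpart for a variety with a potential $f$ and a finite group of symmetries. The determinant of each isotypic block of the matrix of integrals $\int e^{-f}\omega$ should be, up to an algebraic factor, the exponential of an algebraic number times a product of gamma values prescribed by the irregular Hodge numbers. For non-constant potentials, we prove this in every degree in dimension at most three, and in degrees at most two in every dimension. No tameness is assumed. In general we obtain the alternating version. The proof compares the determinant of a Laplace transform with the Saito--Terasoma formula.
\end{abstract}

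\maketitle

\tableofcontents

\section{Introduction}

Exponential periods are the integrals $\int e^{-f}\omega$ in which $f$ is a regular function and $\omega$ a differential form on a variety over $\alg$. They have been studied by Deligne \cite{DMR07}, Terasoma \cite{Ter96}, Bloch and Esnault \cite{BE00}, Kontsevich and Zagier \cite{KZ01}, and Fres\'an and Jossen \cite{FJ}. When $f=0$ and a finite group acts on the variety, a conjecture of Gross and Deligne \cite{Gro78} predicts that the Hodge numbers determine the determinant of each isotypic block of the period matrix. Our subject is the same question for arbitrary $f$.

\subsection{Two classical formulas} \

\noindent
For $f=y^d+z^d$ and integers $0<a,b<d$, integration along the level curves gives
$$
\int_0^\infty\!\!\int_0^\infty e^{-f}y^{a-1}z^{b-1}\,dy\,dz=\frac{1}{d^2}\,B\Big(\frac ad,\frac bd\Big)\,\Gamma\Big(\frac{a+b}{d}\Big).
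$$
The beta value is an ordinary period of the curve $f=1$. The gamma value records the monodromy of the curves $f=t$ as $t$ turns around infinity.

This computation depends on homogeneity. For $f=z^3/3-sz$, the periods are values of the Airy functions and of their derivatives, and it no longer applies. Their determinant, however, is governed by
$$
\mathrm{Ai}(s)\,\mathrm{Bi}'(s)-\mathrm{Ai}'(s)\,\mathrm{Bi}(s)=1/\pi,
$$
and is an algebraic multiple of $\Gamma(1/3)\Gamma(2/3)$. The fibers of $f$ are finite, so their periods are algebraic, while $1/3$ and $2/3$ are again the non-zero exponents of the monodromy at infinity.

We shall see that the determinant always factors in this way, separately in each degree. The classical factor is the determinant of periods of the variety \emph{relative to a fiber}. In degree $j$ it is controlled by the cohomology of the general fiber in degree $j-1$, together with contributions from special fibers. This gain of one degree allows us to go further for non-constant $f$ than one can for $f=0$.

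\subsection{Plan} \

\noindent
Sect.~\ref{sec-main} contains the conjecture and the statements. In Sect.~\ref{sec-line} we compute determinants on the affine line and prove the factorization just described. Sect.~\ref{sec-class} treats ordinary periods in the presence of a finite group. The main theorem is proved in Sect.~\ref{sec-proof}.

\subsection{Conventions}

\begin{itemize}
\item Varieties are quasi-projective over a subfield $k$ of $\alg\subset\CC$. They need not be connected.
\item We write $a\sim b$ if $a/b\in\alg^\times$. The group $\CC^\times/\alg^\times$ is uniquely divisible, and we regard it as a $\QQ$-vector space.
\item For $a\in\QQ/\ZZ$, $\{a\}$ is the representative in $[0,1)$.
\item Let a regular singular connection on a curve have quasi-unipotent local monodromy. Its \emph{exponents} at a point are the eigenvalues of the residue of Deligne's canonical extension. They lie in $\QQ\cap[0,1)$ and are counted with multiplicity.
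\item If $\chi$ is the character of a $\alg$-representation $V_\chi$ of a finite group $G$, we put $H_\chi=\mathrm{Hom}_G(V_\chi,H)$, after extending the scalars of $H$ to $\alg$. For $\lambda\in\widehat\ZZ^\times$ we put $\chi^\lambda(g)=\chi(g^\lambda)$.
\end{itemize}

\section{Main results}\label{sec-main}

\subsection{Exponential periods} \

\noindent
Let $F\subseteq k$ be subfields of $\alg$.

\begin{definition}
A \emph{period structure} over $(k,F)$ consists of finite-dimensional vector spaces $H_{dR}$ over $k$ and $H_B$ over $F$, with an isomorphism $H_{dR}\otimes\CC\simeq H_B\otimes\CC$. The determinant of this isomorphism in rational bases is denoted by $\det H\in\CC^\times/k^\times$.
\end{definition}

Let $X$ be a smooth $k$-variety of pure dimension $n$, let $Y\subset X$ be a simple normal crossings divisor, and let $f\colon X\to\Aff^1$ be a regular function. These data define period structures $H^j(X,Y,f)$ over $(k,\QQ)$. The de Rham component is the cohomology of forms on $X$ relative to $Y$, with differential $d-df\wedge$. The Betti component is
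$$
H^j\big(X(\CC),\,Y(\CC)\cup\{\re f\geq\rho\};\,\QQ\big),\qquad \rho\gg0.
$$
The comparison integrates $e^{-f}\omega$ over chains along which $e^{-f}$ decays rapidly \cite{Sab96, HR08}. We omit $Y$ when it is empty, and write $X_t=f^{-1}(t)$.

Suppose that $k=\alg$ and that a finite group $G$ acts on $(X,Y)$, leaving $f$ invariant. To a degree $j$ and a character $\chi$ we attach two invariants.
\begin{itemize}
\item The numbers $\gamma_1,\ldots,\gamma_r$ are the exponents at $t=\infty$ of the Gauss--Manin connection on $H^{j-1}(X_t,Y\cap X_t)_\chi$.
\item The algebraic number $c=\sum_s\mu_s\, s$ is the sum of the critical values in degree $j$. Here $\mu_s$ is the dimension of the vanishing cycles at $s\in\CC$ of the perverse sheaf ${}^p\Hc^j(Rf_*u_!\QQ)_\chi$, and $u\colon X\setminus Y\to X$ is the inclusion.
\end{itemize}

\subsection{The conjecture} \

\noindent
Let $\Hc$ be the $\QQ$-vector space of locally constant functions $p\colon\widehat\ZZ^\times\to\QQ$ such that $p(\lambda)+p(-\lambda)$ is constant. It is spanned by the functions $\langle a\rangle\colon\lambda\mapsto\{\lambda a\}$ for $a\in\QQ/\ZZ$ \cite[Lemme 6.12]{Del77}. By the theorem of Koblitz and Ogus \cite{KO79}, the rule $\langle a\rangle\mapsto\Gamma(1-\{a\})$ extends to a linear map
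$$
\Gam\colon\Hc\longrightarrow\CC^\times/\alg^\times.
$$
It sends the constant function $1$ to $\pi$.

For a mixed Hodge structure $H$ with an action of $G$, put
$$
m(H_\chi)=\sum_q q\dim\gr_F^qH_\chi,\qquad p_{H,\chi}(\lambda)=m(H_{\chi^\lambda}).
$$
Then $p_{H,\chi}\in\Hc$, because $p_{H,\chi}(\lambda)+p_{H,\chi}(-\lambda)=\sum_w w\dim\gr^W_wH_\chi$. When $H$ is a cohomology group over $\alg$, the Gross--Deligne conjecture predicts
\begin{equation}\label{classical}
\det H_\chi\sim\Gam(p_{H,\chi}).
\end{equation}

The Hodge numbers of $H^j(X,f)_\chi$ are indexed by rational numbers. For $q\in\ZZ$ and $\gamma\in[0,1)$, let $h^{q+\gamma}_\chi$ be the dimension of $\gr^q_F$ of the part of exponent $\gamma$ in the limit mixed Hodge structure of $H^j(X,X_t)_\chi$ at $t=\infty$. We call these the \emph{irregular Hodge numbers}. For the comparison with the filtration of Deligne and Yu \cite{DMR07,Yu14}, which we shall not use, see \cite{SY15} and the appendix to \cite{FSY22}. Put
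$$
p^j_\chi(\lambda)=\sum_{\alpha\in\QQ}\alpha\,h^\alpha_{\chi^\lambda}.
$$

The local systems $H^j(X,X_t)$ and $H^{j-1}(X_t)$ differ by constant ones, so they have the same non-zero exponents. Since the monodromy is defined over $\QQ$, the exponents for $\chi^\lambda$ are the $\{\lambda\gamma_i\}$. Finally, passage to the limit preserves the dimensions of the spaces $\gr^q_F$. Hence, for all but finitely many $x\in\alg$,
\begin{equation}\label{moment}
p^j_\chi=p_{H^j(X,X_x),\chi}+\sum_{i=1}^r\langle\gamma_i\rangle\ \in\Hc.
\end{equation}

\begin{conjecture}\label{conj}
One has $\det H^j(X,f)_\chi\sim e^{-c}\,\Gam(p^j_\chi)$.
\end{conjecture}

This formulation combines \eqref{classical} with the principle, due to Anderson \cite{And86} and Deligne \cite{DMR07}, that a single gamma value has a fractional Hodge type. For example, if $f=z^d$, the form $z^{a-1}dz$ has index $\alpha=1-a/d$ and period $\Gamma(a/d)$. For $f=0$ one recovers \eqref{classical} for $H^j(X)$.

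\subsection{Main results}

\begin{maintheorem}\label{thmA}
Let $X$ be a smooth variety of pure dimension $n$ over $\alg$ with an action of a finite group $G$. Let $f$ be an invariant regular function and $\chi$ a character of $G$.
\begin{enumerate}
\item[(i)] Assume that $f$ is non-constant on each component of $X$. If $n\leq3$, then Conjecture~\ref{conj} holds in every degree. For arbitrary $n$, it holds in degrees $j\leq2$ and $j\geq 2n-1$.
\item[(ii)] If $\chi$ is real-valued, Conjecture~\ref{conj} holds in every degree.
\item[(iii)] In all cases, the alternating product over $j$ of the relations in Conjecture~\ref{conj} holds. In particular, the conjecture is true whenever $H^j(X,f)_\chi$ vanishes in all degrees but one.
\end{enumerate}
\end{maintheorem}

\begin{remark}
The closest earlier results concern $f=0$. Fres\'an \cite{Fre17}, refining work of Maillot and R\"ossler \cite{MR04}, proved the alternating form of \eqref{classical} for cyclic groups acting on smooth projective varieties. His theorem is one of our tools. The relation \eqref{classical} is also known for motives of abelian type, see Anderson \cite{And82} and Kahn and Otsubo \cite{KO26}. Together these results cover surfaces. To our knowledge, \eqref{classical} is open for $H^2$ and $H^3$ of threefolds.
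\end{remark}

\begin{remark}
We do not prove Conjecture~\ref{conj} in full, and the bounds $n\leq3$ and $j\leq2$ cannot be raised without progress on the classical problem. Indeed,
$$
H^{j+1}(T\times\Aff^1,z^2)=H^j(T)\otimes H^1(\Aff^1,z^2).
$$
Thus the case $n=4$, $j=3$ already contains \eqref{classical} for $H^2$ of every threefold $T$.
\end{remark}

\begin{example}
Let $X_0$ be smooth and connected of dimension at most three, with a non-constant function $f$ and units $g_1,\ldots,g_\ell$. Theorem~\ref{thmA} applies to the cover defined by the equations $y_i^d=g_i$. It gives, in each degree, the determinant of the integrals $\int e^{-f}g_1^{a_1}\cdots g_\ell^{a_\ell}\,\omega$ for $a_i\in\frac1d\ZZ$. The exponents may be resonant, and $f$ may have non-isolated critical points and arbitrary behavior at infinity.
\end{example}

The first step towards Theorem~\ref{thmA} is the factorization announced in the introduction.

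\begin{maintheorem}\label{thmB}
For all $(X,Y,f)$, $G$, $\chi$ and $j$ as above, and all but finitely many $x\in\alg$,
$$
\det H^j(X,Y,f)_\chi\ \sim\ e^{-c}\cdot\det H^j(X,Y\cup X_x)_\chi\cdot\prod_{i=1}^r\Gamma(1-\gamma_i).
$$
\end{maintheorem}

Without a group, the proof also controls the algebraic factor.

\begin{maintheorem}\label{thmC}
Let $(X,Y,f)$ be defined over $k\subseteq\alg$. Let $W$ be the sum of the weights of $H^j(X,Y\cup X_x)$ for general $x$, counted with multiplicity, and let $\nu$ be the number of non-zero $\gamma_i$. Then $c\in k$ and
$$
\big(\det H^j(X,Y,f)\big)^2\in k^\times\cdot\pi^{W+\nu}\cdot e^{-2c}.
$$
\end{maintheorem}

\begin{remark}
For $k=\QQ$ the determinant therefore lies in $\sqrt{\QQ^\times}\cdot\sqrt\pi^{\,\ZZ}\cdot\exp(\QQ)$, as asserted without proof in \cite[\S4.3]{KZ01}. The general shape of Theorems~\ref{thmB} and~\ref{thmC} is also what the description of rank one exponential motives in \cite{FJ} leads one to expect. For Theorem~\ref{thmA} we need the explicit identification of the classical factor.
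\end{remark}

\section{Determinants on the affine line}\label{sec-line}

In this section, either $F=k=\alg$, or $F=\QQ$ and $k\subseteq\alg$ is arbitrary. We write $a\approx b$ if $(a/b)^2\in k^\times$. In the first case, $\approx$ is the same as $\sim$.

\subsection{Two exact functors}\label{functors} \

\noindent
Let $\Pc$ be the abelian category of triples consisting of
\begin{itemize}
\item a holonomic $\mathcal D$-module $N$ on $\Aff^1_k$, with regular singularities and rational exponents, including at infinity;
\item a perverse sheaf $V$ of $F$-vector spaces on $\CC$;
\item an isomorphism $\mathrm{DR}(N^{\mathrm{an}})\simeq V\otimes\CC$.
\end{itemize}
We denote the triple by $N$ and attach to it two period structures over $(k,F)$.

For a point $x\in k$ at which $N$ is not singular, $R_x(N)$ is the cohomology of $\Aff^1$ relative to $x$. Its Betti component is $H^0(\CC,\{x\};V)$. The structure $E(N)$ has components
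$$
N/(\partial_t-1)N\qquad\text{and}\qquad H^0(\CC,\{\re t\geq\rho\};V),\quad\rho\gg0.
$$
Its comparison isomorphism is induced by multiplication by $e^{-t}$ and is functorial in $N$ \cite{Sab96}.

In both cases the cohomology vanishes in non-zero degrees. In positive degrees this follows from Artin's vanishing theorem. In degree $-1$ it follows because $\Hc^{-1}V$ has no sections with finite support. Hence $R_x$ and $E$ are exact.

Given $(X,Y,f)$, the Riemann--Hilbert correspondence makes ${}^p\Hc^j(Rf_*u_!\QQ)$ into an object $N^j$ of $\Pc$. Over a dense open set it is the Gauss--Manin connection on $H^{j-1}(X_t,Y\cap X_t)$. By the vanishing just noted, the Leray spectral sequences give, for general $x$,
\begin{equation}\label{leray}
H^j(X,Y,f)=E(N^j),\qquad H^j(X,Y\cup X_x)=R_x(N^j).
\end{equation}

For $N\in\Pc$, put $c(N)=\sum_s\mu_s\, s$, where $\mu_s$ is the dimension of the vanishing cycles at $s$. This number lies in $k$.

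\begin{proposition}\label{compare}
For all but finitely many $x\in k$,
$$
\det E(N)\approx e^{-c(N)}\cdot\det R_x(N)\cdot\prod_\gamma\Gamma(1-\gamma),
$$
where $\gamma$ runs through the exponents of $N$ at infinity.
\end{proposition}

We shall prove this by computing both determinants for a Fuchsian system.

\subsection{Fuchsian systems}\label{fuchs} \

\noindent
Let $h\in k[t]$ be monic and squarefree, with set of roots $S$, and put $U=\Aff^1\setminus S$. Let $M$ be the restriction to $U$ of an object of $\Pc$ that has no singularities on $U$. It is a connection of some rank $r$, with an $F$-structure on its horizontal sections. Its direct image to $\Aff^1$ is an object $M_*$ of $\Pc$.

\begin{lemma}\label{trivial}
After shrinking $U$, the bundle $M$ has a basis $e$, defined over $k$, such that
$$
\nabla e=e\cdot\sum_{s\in S}A_s\frac{dt}{t-s}
$$
and all eigenvalues of the constant matrices $A_s$ are negative rational numbers.
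\end{lemma}

\begin{proof}
Write a logarithmic extension of $M$ to $\PP^1_k$ as $\bigoplus\Oc(d_i)$. Twist one summand by $\pm[y]$, where $y\in U(k)$. In the new local basis, the entries of the connection matrix are multiplied by $(t-y)^{\pm1}$ or by $1$, and one diagonal entry acquires a simple pole. The connection thus remains logarithmic. Repeating this at distinct points, which we add to $S$, makes the bundle trivial, and the connection then has the stated form. Multiplying $e$ by $h^{-b}$ replaces each $A_s$ by $A_s-b$. Take $b$ large.
\end{proof}

Assume from now on that $U$ is as in the lemma. Let $\Phi(t)$ be the matrix that pairs an $F$-basis of horizontal sections of the dual of $M$ with $e$. Then $\Phi'=\Phi\sum A_s/(t-s)$, so
$$
w(t):=\det\Phi(t)=w_0\prod_{s\in S}(t-s)^{\tau_s},\qquad\tau_s=\operatorname{tr}A_s\in\QQ.
$$
For $y\in U(k)$ we have $\det M_y=w(y)$. Put $\ell_s=\lim_{t\to s}(t-s)^{-\tau_s}w(t)$. For any choice of branches, and any closed point $y$ of $U$,
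\begin{equation}\label{wrel}
\prod_{y'\in y(\alg)}w(y')\approx w_0^{\deg y},\qquad\prod_{s\in S}\ell_s\approx w_0^{|S|},\qquad e^{i\pi\tau_s}\approx1.
\end{equation}
If $k=\alg$, this is clear from the rationality of the $\tau_s$. If $F=\QQ$, the local monodromies of $\det M$ are roots of unity in $\QQ$, so $2\tau_s\in\ZZ$. Moreover $\tau_s$ is constant on Galois orbits over $k$. Hence $(w/w_0)^2\in k(t)$, and \eqref{wrel} follows.

\subsection{The ordinary determinant} \

\noindent
We use the main theorem of \cite{ST97} for open subsets of the line.

\begin{theorem}[Saito--Terasoma]\label{ST}
There are a number $\delta$ with $\delta^2\in k^\times$ and a zero-cycle $\sum n_y[y]$ on $U$, of degree $1-|S|$, such that in $\CC^\times/k^\times$
$$
\frac{\det H^0(U,M)}{\det H^1(U,M)}=\big(\delta\,(2\pi i)^{-|S|}\big)^r\cdot\prod_y\prod_{y'\in y(\alg)}w(y')^{n_y}\cdot\prod_{s\in S\cup\{\infty\}}\ \prod_{\gamma\text{ at }s}\Gamma(1-\gamma).
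$$
The last product runs over the exponents of $M$ at $s$.
\end{theorem}

The first factor is the $r$-th power of the same ratio for the trivial connection. The zero-cycle represents the relative canonical class. The last factor is the gamma factor of the dual connection.

Combining the theorem with \eqref{wrel} and the exact sequence
\begin{equation}\label{relseq}
0\to H^0(U,M)\to M_x\to R_x(M_*)\to H^1(U,M)\to0,
\end{equation}
we obtain, for every $x\in U(k)$,
\begin{equation}\label{detR}
\det R_x(M_*)\approx(2\pi i)^{r|S|}\,w_0^{|S|}\prod_{s\in S\cup\{\infty\}}\ \prod_{\gamma\text{ at }s}\Gamma(1-\gamma)^{-1}.
\end{equation}

\subsection{The exponential determinant} \

\noindent
The next lemma is a product formula of the kind obtained by Terasoma \cite{Ter96}, and for general connections on curves by Beilinson \cite{Bei09}. We include a proof in order to keep track of the fields of definition. The method, a differential equation for the determinant followed by an asymptotic evaluation, is classical; compare \cite{BE00}.

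\begin{lemma}\label{laplace}
One has
$$
\det E(M_*)\approx e^{-r\sum_{s\in S}s}\,(2\pi i)^{r|S|}\,w_0^{|S|}\prod_{s\in S}\ \prod_{\gamma\text{ at }s}\Gamma(1-\gamma)^{-1}.
$$
\end{lemma}

\begin{proof}
Choose $\theta$ with $|\theta|<\pi/2$ such that the closed rays $s+\mathbb R_{\geq0}e^{i\theta}$ are pairwise disjoint. Let $C_s$ be the contour that comes from infinity along the ray, turns once positively around $s$, and returns. The contours $C_s$, each equipped with an $F$-basis of horizontal sections of the dual of $M$, form a basis of the dual of $E(M_*)_B$. This space has dimension $r|S|$. For real $z>0$, let $P(z)$ be the matrix with $r\times r$ blocks
$$
P_{s,s'}(z)=\int_{C_s}e^{-zt}\,\Phi(t)\,\frac{dt}{t-s'},\qquad s,s'\in S.
$$

\emph{Step 1.} Integration by parts gives $z\int_{C_s}e^{-zt}\Phi\,dt=\sum_{s''}P_{s,s''}A_{s''}$. Since $t/(t-s')=1+s'/(t-s')$, it follows that
$$
\frac{d}{dz}P_{s,s'}=-s'P_{s,s'}-\frac1z\sum_{s''}P_{s,s''}A_{s''}.
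$$
Therefore $\det P(z)=C\,z^{-\sum\tau_s}\,e^{-zr\sum s}$ for some constant $C$.

\emph{Step 2.} We find $C$ by letting $z\to\infty$. On $C_s$ substitute $t=s+v/z$, and let $v$ run along the contour $C_0$ formed by the ray $[1,\infty)e^{i\theta}$ and the unit circle. Put
$$
\Psi_z(v)=\Phi(s+e^{i\theta}/z)^{-1}\,\Phi(s+v/z).
$$
Then
$$
\Psi_z(e^{i\theta})=1,\qquad\Psi_z'=\Psi_z\sum_{s'}\frac{A_{s'}}{v+z(s-s')}.
$$
By the choice of $\theta$, there is $\kappa>0$ such that $|v+z(s-s')|\geq\kappa|v|$ on $C_0$ for all large $z$. Gronwall's inequality bounds $\Psi_z(v)$ by a constant times a power of $|v|$, uniformly in $z$. Furthermore $\Psi_z(v)\to(e^{-i\theta}v)^{A_s}$ locally uniformly. Now
$$
P_{s,s'}(z)=e^{-zs}\,\Phi(s+e^{i\theta}/z)\int_{C_0}e^{-v}\,\Psi_z(v)\,\frac{dv}{v+z(s-s')}.
$$
By dominated convergence, the integral tends to $0$ if $s'\neq s$. If $s'=s$, Hankel's formula shows that it tends to a matrix of determinant
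$$
\prod_ae^{-i\theta a}\,\frac{2\pi i\,e^{i\pi a}}{\Gamma(1-a)},
$$
where $a$ runs through the eigenvalues of $A_s$. Finally, $w(s+e^{i\theta}/z)$ is asymptotic to $\ell_s\,e^{i\theta\tau_s}z^{-\tau_s}$. We conclude that
$$
C=\prod_{s\in S}\Big(\ell_s\,(2\pi i)^r\,e^{i\pi\tau_s}\prod_a\Gamma(1-a)^{-1}\Big).
$$

\emph{Step 3.} All the eigenvalues $a$ are negative, so $C\neq0$. The $r|S|$ forms $e_i\,dt/(t-s')$ are therefore a basis of $E(M_*)_{dR}\otimes\alg$. The forms $e_i\,t^b\,dt/h$, for $0\leq b<|S|$, are then a basis over $k$. The change of basis has determinant a power of the Vandermonde determinant of $S$, up to sign, and this is $\approx1$. Thus $\det E(M_*)\approx\det P(1)$. The lemma follows from \eqref{wrel} and the relation $\Gamma(1-a)\in\QQ^\times\,\Gamma(1-\{a\})$.
\end{proof}

\subsection{Proof of Theorem \ref{thmB}}

\begin{proof}[Proof of Proposition \ref{compare}]
Both sides are multiplicative in short exact sequences. Choose $U$ such that $M=N_{|U}$ is as in Lemma~\ref{trivial}, and let $x\in U(k)$. The kernel and the cokernel of $N\to M_*$ have finite support, so two cases remain.

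For $M_*$ we have $c(M_*)=r\sum s$, and the assertion follows by comparing Lemma~\ref{laplace} with \eqref{detR}.

Suppose that $N$ is supported on $S$. The subspace of $N$ killed by $h$ maps isomorphically onto both $N/\partial_tN$ and $N/(\partial_t-1)N$. The two comparison maps differ by the action of $e^{-t}$ on the complexification of this subspace, whose determinant is $e^{-c(N)}$. There are no exponents at infinity, so the assertion holds.
\end{proof}

Theorem~\ref{thmB} follows from \eqref{leray} and Proposition~\ref{compare}, applied to $N^j_\chi$ with $F=k=\alg$. \qed

\section{Ordinary periods and finite groups}\label{sec-class}

\subsection{The defect} \

\noindent
A \emph{Hodge--de Rham structure} is a period structure over $(k,\QQ)$ with a mixed Hodge structure on $H_B$ whose weight filtration is defined on $H_{dR}$. These objects form an abelian category. It contains the cohomology of pairs of varieties, with or without supports, together with the usual exact sequences and dualities \cite{Del74, Hub95}. We call \emph{geometric} the subquotients of Tate twists of these groups. Their weight graded pieces are subquotients of Tate twists of the cohomology of smooth projective varieties.

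For $k=\alg$ and a Hodge--de Rham structure $H$ with an action of $G$, define the \emph{defect}
$$
\delta(H,\chi)=\det H_\chi\big/\Gam(p_{H,\chi})\ \in\CC^\times/\alg^\times.
$$
Relation \eqref{classical} says that $\delta(H,\chi)=1$. The defect is multiplicative in exact sequences and in sums of characters. It is invariant under Tate twists and satisfies $\delta(H^\vee,\chi)=\delta(H,\bar\chi)^{-1}$. For a graded object we write $\delta(H^*,\chi)$ for the alternating product.

By Frobenius reciprocity, $\delta(H,\mathrm{Ind}\,\psi)=\delta(\mathrm{Res}\,H,\psi)$. Since $\CC^\times/\alg^\times$ is torsion-free, Artin's induction theorem shows that $\delta(H,\cdot)$ is trivial as soon as it is trivial on the one-dimensional characters of the cyclic subgroups of $G$.

\begin{lemma}\label{polar}
Let $H$ be geometric, and put $W=\sum_w w\dim\gr^W_wH$.
\begin{enumerate}
\item[(a)] One has $(\det H)^2\in k^\times\pi^W$.
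\item[(b)] If $k=\alg$ and $G$ acts on $H$, then $\delta(H,\chi)\,\delta(H,\bar\chi)=1$. In particular, $\delta(H,\chi)=1$ for real-valued $\chi$.
\end{enumerate}
\end{lemma}

\begin{proof}
We may assume that $H$ is pure of weight $w$. An ample class and the Lefschetz decomposition provide the cohomology of a smooth projective variety with a polarization that is a morphism of period structures. It restricts to a polarization of every subobject. Taking orthogonal complements, it also polarizes every subquotient. We thus have a perfect pairing $H\otimes H\to\QQ(-w)$, whence $(\det H)^2\in k^\times(2\pi i)^W$. As $W$ is even, this proves (a).

Averaging over $G$ makes the polarization invariant, and it then pairs $H_\chi$ perfectly with $H_{\bar\chi}$. So $\det H_\chi\det H_{\bar\chi}\sim\pi^{w\dim H_\chi}$. On the other hand, $p_{H,\chi}+p_{H,\bar\chi}$ is the constant function $w\dim H_\chi$. This proves (b).
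\end{proof}

\subsection{Proof of Theorem \ref{thmC}} \

\noindent
Apply Proposition~\ref{compare} to $N^j$ with $F=\QQ$. By \eqref{leray} and Lemma~\ref{polar}(a), we have $(\det R_x(N^j))^2\in k^\times\pi^W$. The monodromy at infinity is defined over $\QQ$, so the non-zero exponents are stable under $\gamma\mapsto1-\gamma$. The reflection formula gives
$$
\prod_{\gamma\neq0}\Gamma(1-\gamma)^2=\prod_{\gamma\neq0}\frac{\pi}{\sin\pi\gamma}=(2\pi)^\nu\,\Big|\prod_{\gamma\neq0}\big(1-e^{2\pi i\gamma}\big)\Big|^{-1}.
$$
The last product is the value at $1$ of a polynomial with rational coefficients. The theorem follows. \qed

\subsection{Alternating products} \

\noindent
From now on $k=\alg$. In our notation, \cite[Theorem A]{Fre17} gives the following.

\begin{theorem}[Fres\'an]\label{fresan}
Let $T$ be a connected smooth projective variety over $\alg$ with a faithful action of a cyclic group of order at least $3$, and let $\psi$ be a faithful one-dimensional character of this group. Then $\delta(H^*(T),\psi)=1$.
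\end{theorem}

\begin{lemma}\label{alt}
For every variety $T$ with an action of $G$ and every $\chi$, one has $\delta(H^*_c(T),\chi)=1$. If $T$ is smooth, then also $\delta(H^*(T),\chi)=1$.
\end{lemma}

\begin{proof}
The second assertion follows from the first by Poincar\'e duality. For the first, we may assume that $G$ is cyclic and that $\chi=\psi$ is one-dimensional. Replacing $T$ by $T/\ker\psi$, we may assume that $\psi$ is faithful.

We argue by induction on $\dim T$. By equivariant compactification and resolution, $T$ has a dense invariant open subset in common with a smooth projective $G$-variety. The excision sequences and the induction hypothesis reduce us to the case where $T$ is smooth and projective. Frobenius reciprocity then reduces us to a single component, with $G$ replaced by its stabilizer, on which $\psi$ is still faithful.

If the action on this component is not faithful, the $\psi^\lambda$-parts of its cohomology are all zero. If $|G|\leq2$, Lemma~\ref{polar}(b) applies. The remaining case is Theorem~\ref{fresan}.
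\end{proof}

\subsection{Structures of level at most one} \

\noindent
Let $\Ac$ be the class of Hodge--de Rham structures whose simple constituents are Tate twists of $\QQ$ or of $H^1$ of abelian varieties over $\alg$. It is closed under subquotients, extensions, duals and Tate twists.

A subobject of $H^1(A)$ is determined by its Betti component, so it is $H^1$ of a quotient of $A$. In particular $H^1(A)\in\Ac$ for every abelian variety $A$. The weight spectral sequences then show that $H^i(T)$ and $H^i_c(T)$ lie in $\Ac$ for every variety $T$ and every $i\leq1$.

\begin{lemma}\label{levelone}
If $H\in\Ac$ carries an action of $G$, then $\delta(H,\chi)=1$ for all $\chi$.
\end{lemma}

This is a case of the results on motives of abelian type in \cite{And82, KO26}. We derive it from Lemma~\ref{alt}, using the cotangent sums that also appear in the approach of \cite{MR04}.

\begin{proof}
The socle filtration of $H$ and the isotypic decomposition of its graded pieces are stable under $G$. The case of a sum of Tate structures is immediate. We may therefore assume that $H=H^1(A)$, where $G$ acts on $A$ up to isogeny. We may also assume that $G$ is generated by one element $g$. After an isogeny and a decomposition of $A$ into factors, $g$ is an automorphism of $A$ whose eigenvalues on $H$ are the primitive $d$-th roots of unity, each with the same multiplicity $r\geq1$. By Lemma~\ref{polar}(b), we may take $d\geq3$.

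Put $\zeta=e^{2\pi i/d}$, and let $\delta_a$ be the defect of the $\zeta^a$-eigenspace $H_a$, for $a\in(\ZZ/d)^\times$. We have $H^*(A)=\bigotimes_a\bigwedge^*H_a$, and the determinant of $\bigwedge^iH_a$ is the $\binom{r-1}{i-1}$-th power of that of $H_a$. The same rule governs the numbers $m$. Hence the alternating defect of the $\zeta^b$-eigenspace of $H^*(A)$ is $\prod_a\delta_a^{n_{a,b}}$, where
$$
\sum_{b\in\ZZ/d}n_{a,b}\,z^b\equiv-z^a(1-z^a)^{r-1}\prod_{a'\neq a}(1-z^{a'})^r\pmod{z^d-1}.
$$
All these defects are trivial by Lemma~\ref{alt}. Set $z=\zeta$ and divide by the non-zero number $-\prod_{a'}(1-\zeta^{a'})^r$. We get
$$
\sum_a\delta_a\otimes\frac{\zeta^a}{1-\zeta^a}=0\qquad\text{in }(\CC^\times/\alg^\times)\otimes_\QQ\CC.
$$
Since $\delta_{-a}=\delta_a^{-1}$ by Lemma~\ref{polar}(b), this becomes $\sum_{0<a<d/2}\delta_a\otimes\cot(\pi a/d)=0$. The numbers $\cot(\pi a/d)$, for $0<a<d/2$ prime to $d$, are linearly independent over $\QQ$ by the theorem of Chowla and Okada \cite{Oka81}. So all $\delta_a$ are trivial.
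\end{proof}

\subsection{Fibrations over the line}\label{fibr} \

\noindent
Let $(X,f)$ and $G$ be as in Theorem~\ref{thmA}. Choose $U=\Aff^1\setminus S$ so small that the following two conditions hold.
\begin{itemize}
\item The variety $X_U=f^{-1}(U)$ is the complement of a relative normal crossings divisor in a smooth projective $U$-scheme.
\item Lemma~\ref{trivial} applies on $U$ to the parts of all the $R^if_*\QQ$ attached to the irreducible characters of $G$.
\end{itemize}
Fix $x\in U(\alg)$. The next statement is close in spirit to the work of Asakura and Fres\'an \cite{AF} on variations over curves.

\begin{proposition}\label{curve}
For all $j$ and $\chi$,
$$
\delta\big(H^j(X_U,X_x),\chi\big)=\delta\big(H^{j-1}(X_x),\chi\big)^{|S|}.
$$
\end{proposition}

\begin{proof}
Let $V$ be the admissible variation of mixed Hodge structure $R^{j-1}f_*\QQ$ on $U$, and let $M=V_\chi$, of rank $r$. The pair $(U,x)$ has cohomology only in degree one, so $H^j(X_U,X_x)_\chi=H^1(U,x;M)=R_x(M_*)$. Below, $\gamma$ runs through the exponents of $M$ at all points of $D=S\cup\{\infty\}$. By \eqref{detR} and \eqref{wrel},
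\begin{equation}\label{curveper}
\det H^j(X_U,X_x)_\chi\sim(\det M_x)^{|S|}\,\pi^{r|S|}\prod_\gamma\Gamma(1-\gamma)^{-1}.
\end{equation}

Let $\overline M$ be the canonical extension to $\PP^1$, and put $\Omega=\Omega^1_{\PP^1}(\log D)$, of degree $|S|-1$. The Hodge filtration on $H^*(U,M)$ is induced by that of the complex $\overline M\to\overline M\otimes\Omega$. The associated spectral sequence degenerates at $E_1$, and these Hodge structures are compatible with the Leray spectral sequence \cite{SZ85, Sai90}. Writing $\mathrm{eu}$ for the Euler characteristic of a coherent sheaf, we find
\begin{align*}
m(H^0(U,M))-m(H^1(U,M))&=\sum_q q\,\Big(\mathrm{eu}(\gr^q_F\overline M)-\mathrm{eu}(\gr^{q-1}_F\overline M\otimes\Omega)\Big)\\
&=(1-|S|)\,m(M_x)-\mathrm{eu}(\overline M\otimes\Omega).
\end{align*}
The residue theorem gives $\deg\overline M=-\sum\gamma$. By Riemann--Roch, $\mathrm{eu}(\overline M\otimes\Omega)=r|S|-\sum\gamma$. The sequence \eqref{relseq} now yields
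$$
m\big(H^j(X_U,X_x)_\chi\big)=|S|\,m(M_x)+r|S|-\sum_\gamma\gamma.
$$
Replacing $\chi$ by $\chi^\lambda$ replaces each $\gamma$ by $\{\lambda\gamma\}$. Hence
$$
p_{H^j(X_U,X_x),\chi}=|S|\,p_{V_x,\chi}+r|S|-\sum_\gamma\langle\gamma\rangle.
$$
Apply $\Gam$ and compare with \eqref{curveper}.
\end{proof}

\section{Proof of Theorem \ref{thmA}}\label{sec-proof}

\subsection{Reduction to relative cohomology} \

\noindent
Fix a general $x\in\alg$. By Theorem~\ref{thmB} and \eqref{moment},
\begin{equation}\label{reduction}
\frac{\det H^j(X,f)_\chi}{e^{-c}\,\Gam(p^j_\chi)}=\delta\big(H^j(X,X_x),\chi\big)\qquad\text{in }\CC^\times/\alg^\times.
\end{equation}
Part (ii) follows from Lemma~\ref{polar}(b).

The alternating product of the right hand sides of \eqref{reduction} is
$$
\delta(H^*(X),\chi)\big/\delta(H^*(X_x),\chi),
$$
which is trivial by Lemma~\ref{alt}. If $H^j(X,f)_\chi=0$, then $H^j(X,X_x)_{\chi^\lambda}=0$ for all $\lambda$, because these spaces have the same dimension. Such a degree contributes the factor $1$. This proves (iii).

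\subsection{Removing the special fibers} \

\noindent
Assume now that $f$ is non-constant on each component of $X$. Choose a smooth variety $\overline X$ containing $X$ as a dense open subset, such that $f$ extends to a projective morphism $\bar f\colon\overline X\to\Aff^1$. Take $U$ as in paragraph~\ref{fibr}, with $\bar f$ smooth over $U$ and $x\in U$. The closed subset $Z=f^{-1}(S)$ is nowhere dense in $X$. We have a $G$-equivariant exact sequence
\begin{equation}\label{supports}
H^j_Z(X)\longrightarrow H^j(X,X_x)\longrightarrow H^j(X_U,X_x)\longrightarrow H^{j+1}_Z(X).
\end{equation}
Let $I^j$ be the image of the first map. By Lemma~\ref{levelone} and Proposition~\ref{curve}, the right hand side of \eqref{reduction} is trivial provided that
\begin{equation}\label{star}
I^j,\quad H^{j+1}_Z(X)\quad\text{and}\quad H^{j-1}(X_x)\quad\text{belong to }\Ac.
\end{equation}
This condition no longer involves $G$.

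\begin{lemma}\label{ends}
Let $Z$ be a nowhere dense closed subset of a smooth variety $X$ of pure dimension $n$. Then $H^i_Z(X)\in\Ac$ for $i\leq3$ and for $i\geq2n-1$.
\end{lemma}

\begin{proof}
Let $Z'\subset Z$ be a closed subset, of codimension at least two in $X$, such that $Z\setminus Z'$ is a smooth divisor in $X\setminus Z'$. For $i\leq3$ we have $H^i_{Z'}(X)=0$. Hence $H^i_Z(X)$ embeds into
$$
H^i_{Z\setminus Z'}(X\setminus Z')=H^{i-2}(Z\setminus Z')(-1),
$$
which lies in $\Ac$. For $i\geq2n-1$, the group $H^i_Z(X)$ is a twist of the dual of $H^{2n-i}_c(Z)$, which also lies in $\Ac$.
\end{proof}

The fiber $X_x$ is smooth of dimension $n-1$. So $H^{j-1}(X_x)\in\Ac$ for $j\leq2$ and, by Poincar\'e duality, for $j\geq2n-2$. Together with Lemma~\ref{ends}, this gives \eqref{star} for $j\leq2$ and for $j\geq2n-1$. The second assertion of (i) follows, and so does the first one when $n\leq2$.

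\subsection{End of the proof} \

\noindent
Let $n=3$. The degrees $3$ and $4$ remain, and by (iii) it suffices to treat $j=4$. We already know that $H^5_Z(X)$ and $H^3(X_x)$ lie in $\Ac$. The group $H^4_Z(X)$ need not lie in $\Ac$, since it involves the second cohomology of the surface $Z$. We show that its image $I^4$ does.

Put $\overline Z=\bar f^{-1}(S)$, and let $\overline I^{\,j}$ be the image of $H^j_{\overline Z}(\overline X)$ in $H^j(\overline X,\overline X_x)$. By the analogue of \eqref{supports},
$$
\overline I^{\,j}=\ker\big(H^j(\overline X,\overline X_x)\longrightarrow H^j(\overline X_U,\overline X_x)\big).
$$
Let $\eta$ be the class of a relatively ample line bundle on $\overline X$. The relative hard Lefschetz theorem \cite[Th\'eor\`eme 6.2.10]{BBD82} states that
$$
\eta\colon{}^p\Hc^2(R\bar f_*\QQ)\longrightarrow{}^p\Hc^4(R\bar f_*\QQ)(1)
$$
is an isomorphism. Apply $R_x$, both over $\Aff^1$ and over $U$, and use \eqref{leray}. We see that cup product with $\eta$ induces compatible isomorphisms of Hodge--de Rham structures
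$$
H^2(\overline X,\overline X_x)\simeq H^4(\overline X,\overline X_x)(1),\qquad H^2(\overline X_U,\overline X_x)\simeq H^4(\overline X_U,\overline X_x)(1).
$$
Hence $\overline I^{\,4}\simeq\overline I^{\,2}(-1)$. This is a quotient of $H^2_{\overline Z}(\overline X)(-1)$, so it lies in $\Ac$ by Lemma~\ref{ends}.

Finally, let $B=\overline Z\setminus Z$, a closed subset of $\overline X$. By excision there is an exact sequence
$$
H^4_{\overline Z}(\overline X)\longrightarrow H^4_Z(X)\longrightarrow H^5_B(\overline X),
$$
whose last term lies in $\Ac$ by Lemma~\ref{ends}. The composite $H^4_{\overline Z}(\overline X)\to H^4_Z(X)\to H^4(X,X_x)$ factors through $\overline I^{\,4}$. Thus $I^4$ is an extension of a subquotient of $H^5_B(\overline X)$ by a quotient of $\overline I^{\,4}$, and so $I^4\in\Ac$. This establishes \eqref{star} for $j=4$ and completes the proof of Theorem~\ref{thmA}. \qed

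\end{document}
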